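\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\z}{\mathbb Z}
\newcommand{\bbe}{\mathbb E}
\newcommand{\cm}{\mathcal M}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Mod $2$ instanton counts and smooth structures\\ on open $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By counting instantons of small energy modulo $2$ we show that an open
$4$--manifold has continuum many smooth structures if it embeds in a compact
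$4$--manifold, if it has a collared end, or if it can be built with finitely
many handles of index greater than $2$. This includes $Y\times\R$ for every
$3$--manifold $Y$. Nothing is assumed about orientability, fundamental groups,
or intersection forms.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the question whether every open $4$--manifold has
uncountably many smooth structures. Here \emph{open} means connected,
non-compact and without boundary, and smooth structures are counted up to
diffeomorphism. The question goes back to Taubes' theorem for $\R^4$
\cite{Taubes}. To our knowledge it has remained unanswered even for products
$Y\times\R$ with $Y$ a closed $3$--manifold, and for interiors of compact
$4$--manifolds. We will settle both of these cases, along with many others.

The method comes from Fr\o yshov's work on mod~$2$ instanton homology
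\cite{Fr}. He cuts down moduli spaces by the Stiefel--Whitney classes $w_2,w_3$
of the base-point fibration. When an instanton breaks at the trivial
connection, he computes its contribution by a mod~$2$ count in the group
$\SO(3)$ of gluing parameters \cite[Proposition~6.7 and Claim~11.1]{Fr}.
Daemi, Liu, and Miller Eismeier \cite{DLM} showed that the resulting invariant
$q_3$ gives information about indefinite $4$--manifolds.

We apply the class $w_3$, and a count of the same kind, directly to moduli
spaces of very small energy. Neither Floer groups nor periodic ends will be
needed.

\subsection{Statement of main results}

Given a closed connected topological $4$--manifold $Z$, let $Z_\infty$ be the
result of deleting a point $z\in Z$ and forming the connected sum with
infinitely many copies of $\cp\#\cpb$ along disjoint balls converging to $z$.

\begin{thm}[Smooth structures]\label{thm:main}
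Let $M$ be an open topological $4$--manifold which embeds in $Z_\infty$ for
some $Z$. Then there are smooth manifolds $M_I$, indexed by the sets $I$ of
positive integers and all homeomorphic to $M$, such that $M_I$ embeds smoothly
in $M_J$ only if $I\subset J$.
\end{thm}

We say that $M$ has a \emph{collared end} if it has a closed subset
homeomorphic to $Y\times[0,\infty)$ for some closed connected $3$--manifold
$Y$.

\begin{thm}\label{thm:cases}
An open topological $4$--manifold $M$ has continuum many smooth structures in
each of the following cases.
\begin{description}
\item[(i)] $M$ embeds in a compact topological $4$--manifold.
\item[(ii)] $M$ has a collared end.
\item[(iii)] In some smooth structure, there is a proper Morse function
$M\to[0,\infty)$ with only finitely many critical points of index greater
than~$2$.
\end{description}
\end{thm}

\begin{cor}
For every connected $3$--manifold $Y$ without boundary, compact or not,
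$Y\times\R$ has continuum many smooth structures. So does the interior of every
compact connected topological $4$--manifold with non-empty boundary.
\end{cor}

If $Y$ is non-compact, choose a proper Morse function $f:Y\to[0,\infty)$ without
local maxima and apply (iii) to $f+t^2$. The other cases of the corollary follow
from (i).

Uncountably many smooth structures were found by Gompf \cite{G2} on all
punctured $4$--manifolds, and by Ding \cite{Ding}, Fang \cite{Fang}, and Gompf
\cite{G3} under hypotheses relating an end of $M$ to a definite $4$--manifold.
For instance, Fang treats $Y\times\R$ when $Y$ embeds topologically in a
connected sum of copies of $\cp$. These results rest on Taubes' theorem.
Without definiteness, Bi\v zaca and Etnyre \cite{BE} obtained countably many
structures on $Y\times\R$ for all compact $Y$, and Taylor \cite{Taylor} did so
for a larger class of manifolds. Both papers use Furuta's $10/8$ inequality.
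For handlebodies with all indices at most $2$, Gompf \cite{G3} proved by means of
Stein structures that there are always at least two smooth structures, and
infinitely or uncountably many under further assumptions.

Our theorems do not cover all open $4$--manifolds. For example, we make no claim
about infinite connected sums of arbitrary closed manifolds.

The construction has the following by-product. Embeddings in spin manifolds were
obstructed in \cite{BE,Taylor}.

\begin{thm}\label{thm:R4}
There is a smooth manifold homeomorphic to $\R^4$ which does not embed smoothly
in any compact $4$--manifold.
\end{thm}

We now state the gauge-theoretic result on which everything depends. For
$m\ge3$ let $\Gamma_m\subset\SU(2)$ be the binary dihedral group of order $4m$.
Let $S_m:=S^3/\Gamma_m$, oriented as the link of the singularity
$\C^2/\Gamma_m$. For an integral homology $3$--sphere $Y$ let $\tau(Y)$ be the
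least positive number which is congruent modulo $\z$ to plus or minus the
Chern--Simons invariant of a flat $\SU(2)$ connection over $Y$. Since these
invariants form a finite set containing $0$, we have $0<\tau(Y)\le1$.

\begin{thm}[Lower bound on $b^+$]\label{thm:bplus}
Let $W$ be a smooth compact connected oriented $4$--manifold with
$H_1(W;\z)=0$ and
\[\partial W=(-S_{m_1})\cup\dots\cup(-S_{m_n})\cup Y_1\cup\dots\cup Y_r,\]
where $r\ge0$ and the $Y_j$ are integral homology spheres. If
\begin{equation}\label{eqn:small}
\sum_{i=1}^n\frac1{4m_i}<\min\Big(\frac14,\tau(Y_1),\dots,\tau(Y_r)\Big)
\end{equation}
then $b^+(W)\ge n$.
\end{thm}

For $n=1$ this is an argument of the type introduced by Fintushel and Stern
\cite{FS} and Furuta \cite{Furuta}. For general $n$ the closest result is that
of \cite{DLM}, which gives $b^+\ge n$ when the boundary consists of $n$ equally
oriented Poincar\'e spheres. In their inequality any further boundary components
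contribute through $q_3$. What we need is that under \eqref{eqn:small} the $Y_j$
contribute nothing, however many there are. The use of mod~$2$ classes on gluing
parameters when $b^+>0$ originates with Donaldson \cite{D1}.

\subsection{Outline}

Sections~\ref{sec:basic}--\ref{sec:cut} contain the proof of
Theorem~\ref{thm:bplus}. A reader who accepts that theorem can start with
Section~\ref{sec:R4}, after which there is no more gauge theory.

In Sections~\ref{sec:R4} and \ref{sec:construction} we construct a sequence of
exotic $\R^4$'s $R_j$ and rapidly increasing integers $n_j$. The manifold $M_I$
is the end sum of $M$ with $n_j$ copies of $R_j$ for each $j\in I$. Roughly
speaking, $n_j$ disjoint copies of $R_j$ require $n_j$ positive classes in an
ambient manifold. The summands $R_i$ with $i<j$ supply too few. Those with $i>j$
supply arbitrarily many, but each such class can be matched by a boundary
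component $S_m$ with $m$ very large, and so is of no help. The remaining
theorems above are deduced in Section~\ref{sec:proofs}.

\section{Instantons over $\R\times S_m$}\label{sec:basic}

All connections will have structure group $\SU(2)$. The \emph{energy} of a
connection $A$ is $\frac1{8\pi^2}\int|F_A|^2$, normalized so that an instanton of
charge $1$ over $S^4$ has energy $1$. We give $S_m$ the round metric and identify
flat connections over it with representations of $\Gamma_m$. Three of these will
be important:
\begin{itemize}
\item the inclusion $\al:\Gamma_m\to\SU(2)$, which is irreducible;
\item the trivial representation $\theta$;
\item $\theta':=\chi\oplus\chi$, where $\chi:\Gamma_m\to\{\pm1\}$ has as its
kernel the cyclic subgroup of order $2m$.
\end{itemize}

\begin{lemma}\label{lemma:basic}
Let $A$ be a non-flat ASD connection over $\R\times S_m$ of energy less than
$1/4$ whose limit at $-\infty$ is $\al$, $\theta$, or $\theta'$. Then that limit
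is $\al$, the limit at $+\infty$ is $\theta$ or $\theta'$, and the energy is
$1/(4m)$. For each of the two limits at $+\infty$ there is exactly one such $A$
up to gauge equivalence and translation, and it is a regular point of a
$1$--dimensional moduli space.
\end{lemma}

These two connections will be called \emph{basic instantons}.

\begin{proof}
The cylinder is conformal to $(\C^2\setminus0)/\Gamma_m$, with $-\infty$
corresponding to the origin. By removal of singularities, $A$ gives a
$\Gamma_m$--invariant instanton over $S^4=\C^2\cup\infty$ of some charge $d\ge1$.
The energy of $A$ is $d/(4m)$, so $d<m$. The limits of $A$ are the
representations $a,b$ of $\Gamma_m$ on the fibres over $0,\infty$.

The coupled Dirac operator has no kernel on positive spinors. Its kernel $K$ on
negative spinors is a $d$--dimensional representation of $\Gamma_m$. At the
origin the group acts trivially on positive spinors and by $\al$ on negative
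spinors, and at $\infty$ the opposite holds. The Atiyah--Bott fixed point formula
\cite{AB} therefore gives the identity of characters
\begin{equation}\label{eqn:char}
a-b=(\al-2)K.
\end{equation}

We restrict this to the cyclic subgroup of order $2m$, where
$\al=\zeta+\zeta^{-1}$ for a faithful character $\zeta$. There we can write
\[a=\zeta^s+\zeta^{-s},\qquad b=\zeta^l+\zeta^{-l},\qquad
K=\sum_{-m<i\le m}k_i\zeta^i,\]
with $s\in\{0,1\}$, $0\le l\le m$, $k_i\ge0$, and $\sum k_i=d$.
Equation~\eqref{eqn:char} prescribes the second differences
$k_{i+1}-2k_i+k_{i-1}$ for $i\in\z/2m$, so it determines the $k_i$ up to a common
additive constant. Explicitly,
\[k_i=k_0+\max(|i|-s,0)-\max(|i|-l,0).\]
If $l=s$ then $d=2mk_0\ge2m$. If $l>s$ then $k_i\ge1$ for $|i|\ge2$, so
$d\ge2m-3\ge m$. Both are impossible. Hence $s=1$ and $l=0$, so $a=\al$ and
$d=1+2m(k_0-1)$. This forces $d=1$.

An instanton of charge $1$ is determined by its centre and scale
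\cite[Section~3.4]{DK}. By invariance the centre is $0$, and rescaling
corresponds to translation of the cylinder. We may therefore take the instanton
to be the Levi-Civita connection on the negative spin bundle of $S^4$. For the
natural lift of the action one has $(a,b)=(\al,\theta)$. As the connection is
irreducible, the other lifts are obtained by tensoring with homomorphisms
$\Gamma_m\to\{\pm1\}$, and $l=0$ leaves only $\chi$. This lift does have
$a=\al\otimes\chi\cong\al$, because the character of $\al$ vanishes outside
$\ker\chi$. Finally, instantons over $S^4$ are unobstructed, and this remains
true for the invariant part of the deformation complex.
\end{proof}

\section{Moduli spaces}\label{sec:moduli}

Let $W$ be as in Theorem~\ref{thm:bplus} and set $k:=b^+(W)$. Form $\hat W$ by
attaching tubular ends $(-\infty,0]\times S_{m_i}$ and $[0,\infty)\times Y_j$,
and choose a metric which is a product on each end. We refer to
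$(-\infty,0]\times S_{m_i}$ as the \emph{$i$th end}. We use the standard analysis
of the ASD equation over such manifolds, in weighted $L^p_1$ spaces with $p>4$;
see \cite[Chapters~3 and 4]{D3}.

\subsection{An enlarged ASD equation}

For $\si\in\{\al,\theta,\theta'\}^n$ let $|\si|$ be the number of entries equal
to $\al$. We consider connections over $\hat W$ with limit $\si_i$ over the $i$th
end, trivial limit over each $Y_j$, and Chern--Weil integral
\[\kappa_\si:=\sum_{\si_i=\al}\frac1{4m_i}.\]
If all $\si_i=\theta$, the ASD moduli space has expected dimension $-3-3k$.
Grafting a basic instanton onto the $i$th end changes $\si_i$ from $\theta$ or
$\theta'$ to $\al$. It adds $1/(4m_i)$ to the Chern--Weil integral and $1+3$ to
the dimension, the $3$ coming from the gluing parameter. Hence the expected
dimension is $4|\si|-3-3k$ for every $\si$.

Fix a base-point $x_0$ in the interior of $W$ and a small ball around it. By
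unique continuation there are self-dual forms $\omega_1,\dots,\omega_k$ supported
in that ball whose $L^2$ projections form a basis for the $L^2$ harmonic
self-dual forms on $\hat W$. Let $\mathfrak g$ be the fibre of the adjoint bundle
at $x_0$. For $u\in\mathfrak g$ let $u^A$ be the section over the ball obtained
by radial parallel transport using $A$. We study the equation
\begin{equation}\label{eqn:asd}
F_A^+=\sum_{l=1}^k\omega_l\otimes v_l^A+\pi(A)
\end{equation}
for pairs $(A,v)$ with $v=(v_1,\dots,v_k)\in\mathfrak g^k$. Here $\pi$ is a small
holonomy perturbation as in \cite{D2,D3}, supported in $W$ and depending only on
$A|_W$. The terms $\omega_l\otimes v_l^A$ are of the same analytic nature as
$\pi$: they are gauge equivariant, bounded in $L^\infty$ when $v$ is bounded, and
depend smoothly on $A|_W$ in the $C^0$ topology.

For $\eps>0$ let $\cm_\si$ be the space of gauge equivalence classes of solutions
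with $|v|\le\eps$. Its expected dimension is
\begin{equation}\label{eqn:dim}
\dim\cm_\si=4|\si|-3.
\end{equation}
The energy of a solution is $\kappa_\si+\frac1{4\pi^2}\int|F_A^+|^2$. We take
$\eps$ and $\pi$ so small that this is bounded by a constant less than the right
hand side of \eqref{eqn:small}.

\begin{lemma}\label{lemma:compact}
Every sequence in $\cm_\si$ has a subsequence with the following behaviour. There
is a set $D\subset\{i:\si_i=\al\}$ such that one basic instanton slides off the
$i$th end for each $i\in D$, and no other energy is lost. The limit over compact
sets lies in $\cm_{\si'}$, where $\si'_i\in\{\theta,\theta'\}$ for $i\in D$ and
$\si'_i=\si_i$ otherwise.
\end{lemma}

\begin{proof}
There is no bubbling, since the energy is less than $1$. If energy were lost over
$[0,\infty)\times Y_j$, then suitable translates would converge to a non-flat
instanton over $\R\times Y_j$ with trivial limit at $+\infty$. This uses only that
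the trivial connection over $Y_j$ is non-degenerate. The energy of that instanton
would be congruent, up to sign, to the Chern--Simons invariant of a flat
connection. It would thus be at least $\tau(Y_j)$, which is impossible. Over the
$i$th end, apply Lemma~\ref{lemma:basic} to the successive terms of the
chain-limit, starting with the one whose limit at $-\infty$ is $\si_i$.
\end{proof}

\begin{lemma}\label{lemma:red}
If $\eps$ and $\pi$ are small enough then the only point $[A,v]$ of any $\cm_\si$
with $A$ reducible is the trivial connection with $v=0$. The linearization of
\eqref{eqn:asd} at this point is surjective.
\end{lemma}

\begin{proof}
By equivariance, $\pi$ vanishes at the trivial connection. For $\pi=0$ the
linearization at the trivial solution is
$(a,v)\mapsto d^+a-\sum\omega_l\otimes v_l$. By the choice of the $\omega_l$, and
because $b_1(W)=0$, it is an isomorphism on a Coulomb slice. The implicit function
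theorem provides a neighbourhood in which, for all small $\pi$, the trivial
solution is regular and is the only solution.

Suppose there were other reducible solutions for a sequence with $\eps\to0$ and
$\pi\to0$. Since $\al$ is irreducible they have $|\si|=0$, so their energies tend
to zero. A subsequence then converges, with no loss over the ends, to a reducible
flat connection. That connection is trivial because $H_1(W;\z)=0$. This
contradicts the previous paragraph.
\end{proof}

\subsection{The base-point fibration}

Over the irreducible part of $\cm_\si$ the spaces $\mathfrak g$ form an oriented
Euclidean $3$--plane bundle $\bbe$, associated to the base-point fibration. Each
$v_l$ is a section of $\bbe$. Imposing the condition $v_l=0$ thus amounts to
cutting down by $w_3(\bbe)$, as in the definition of the operator $u_3$ in
\cite{Fr}.

Each end with limit $\al$ provides a trivialization of $\bbe$. To define it,
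choose a point $y_i\in S_{m_i}$, a positive orthonormal frame at $y_i$ for the
adjoint bundle of $\al$, and a path which comes in along
$(-\infty,0]\times\{y_i\}$ and ends at $x_0$. If $\si_i=\al$ then the
identification of the limit of $A$ with $\al$ is unique up to sign. Parallel
transport along the path, which converges by exponential decay, therefore gives a
well-defined frame
\[f_i:\R^3\to\bbe_{[A,v]}.\]
It depends smoothly on $[A,v]$. In the situation of Lemma~\ref{lemma:compact} it
converges to the corresponding frame of the limit whenever $i\notin D$.

Together, $v$ and the $f_i$ form a section of the bundle associated to $\bbe$ with
fibre $(\R^3)^k\times\SO(3)^{|\si|}$. Suppose we are given finitely many
$\SO(3)$--invariant submanifolds of these fibres. Then for generic small $\pi$ and
generic frames at the $y_i$, the irreducible solutions are regular and the section
is transverse to the corresponding subbundles. Indeed, an irreducible solution is
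irreducible over $W$ by unique continuation, so variations of $\pi$ span the
cokernel of the linearized equation even when $v$ is held fixed. Varying the frame
at $y_i$ moves $f_i$ arbitrarily and changes nothing else. The claim now follows
from the Sard--Smale theorem. We fix $\eps$, and then choose $\pi$ and the frames
so that all the conditions appearing in the next section are transverse.

\section{Cutting down moduli spaces}\label{sec:cut}

In this section we prove Theorem~\ref{thm:bplus}. Suppose, for contradiction, that
$k<n$. Let $H\subset\SO(3)$ be the set of rotations through the angle $180^\circ$,
which is a copy of $\rp^2$. Fix a unit vector $e\in\R^3$.

\begin{lemma}\label{lemma:model}
Every $u\in S^2\setminus\{-e\}$ is a regular value of the map $H\to S^2$,
$h\mapsto he$, and has exactly one preimage.
\end{lemma}

\begin{proof}
The axis of $h$ must be spanned by $e+u$. This describes a smooth inverse over
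$S^2\setminus\{-e\}$.
\end{proof}

For $0\le j\le k$ let $\cm_j$ be the disjoint union of those $\cm_\si$ for which
$\si_i=\al$ precisely when $i\le j+1$. By \eqref{eqn:dim} it has dimension $4j+1$.
Let $N_j\subset\cm_j$ be defined by the conditions
\begin{equation}\label{eqn:Nj}
|v|=\eps,\qquad v_1=\dots=v_j=0,\qquad
f_i^{-1}f_{i+1}\in H\quad\text{for $1\le i\le j$.}
\end{equation}
These have codimension $1+3j+j$, so $N_j$ has dimension $0$.

In fact $N_j$ is finite. To see this, apply Lemma~\ref{lemma:compact} to a sequence
in $N_j$. The limit has $|v|=\eps$ and is therefore irreducible. Each $i\in D$
lowers the dimension of the moduli space by $4$ and removes at most two conditions
of codimension $1$, namely those involving $f_i$. By transversality, $D$ is empty.

The set $N_k$ is empty, since its points would satisfy both $v=0$ and $|v|=\eps$.
The next two propositions therefore give the desired contradiction.

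\begin{prop}
The number of points of $N_0$ is odd.
\end{prop}

\begin{proof}
The space $\cm_0$ is a $1$--manifold with boundary $N_0$. A sequence leaving every
compact subset of $\cm_0$ has a subsequence whose limit lies in some $\cm_{\si'}$
with $|\si'|=0$. The irreducible part of that space has dimension $-3$ and is
empty. By Lemma~\ref{lemma:red} the limit is the trivial solution, which is
unobstructed. There is exactly one basic instanton from $\al$ to $\theta$, and the
stabilizer of the trivial solution acts transitively on the gluing parameters.
Gluing theory \cite[Section~4.4]{D3} shows that $\cm_0$ has exactly one end.
\end{proof}

\begin{prop}
For $1\le j\le k$ one has $\#N_j\equiv\#N_{j-1}\bmod2$.
\end{prop}

\begin{proof}
Let $L\subset\cm_j$ be defined by \eqref{eqn:Nj}, except that the condition $v_j=0$
is replaced by
\begin{equation}\label{eqn:ray}
v_j=\lambda f_{j+1}e\quad\text{for some $\lambda\ge0$.}
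\end{equation}
This has codimension $2$, so $L$ is a $1$--manifold with boundary $N_j$.

\textbf{Limits of sequences in $L$.} Apply Lemma~\ref{lemma:compact} to a sequence
in $L$ and suppose $D$ is non-empty. As before, the limit is irreducible and
satisfies all the conditions which do not involve an $f_i$ with $i\in D$. An
element $i\le j$ of $D$ removes conditions of total codimension at most $2$, so it
lowers the expected dimension by at least $2$. If $j+1\in D$, we lose
\eqref{eqn:ray} and the condition $f_j^{-1}f_{j+1}\in H$, so the expected dimension
drops by at least $4-3=1$. Since $\dim L=1$, the only possibility is $D=\{j+1\}$.
The limit then lies in $N_{j-1}$.

\textbf{Ends of $L$.} Let $p\in N_{j-1}$. For dimensional reasons $v_j\ne0$ at $p$,
and the unit vector
\[u:=f_j^{-1}v_j/|v_j|\]
is different from $-e$. Let $U$ be a small compact neighbourhood of $p$ in the
moduli space of solutions to \eqref{eqn:asd}, where we allow $|v|$ to exceed $\eps$
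slightly. We assume that $v_j\ne0$ on $U$ and that $U\cap N_{j-1}=\{p\}$.

Whether the limit of $p$ over the $(j+1)$st end is $\theta$ or $\theta'$, exactly
one basic instanton can be attached there. The gluing theorem parametrizes the
solutions near the resulting broken ones by triples
\[(p',h,T)\in U\times\SO(3)\times[T_0,\infty),\]
where $h$ is the gluing parameter and $T$ the length of the neck. As $T\to\infty$,
the quantities $v,f_1,\dots,f_j$ converge uniformly to their values at $p'$. By
exponential decay along the neck, the parallel transport defining $f_{j+1}$
converges uniformly to the composite of parallel transport through the basic
instanton, the gluing parameter, and parallel transport for $p'$. We can therefore
identify the gluing parameters with $\SO(3)$ in such a way that
\[f_j^{-1}f_{j+1}\to h.\]
In the limit, the equations defining $L$ become
\[p'\in N_{j-1},\qquad h\in H,\qquad he=u(p').\]
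By Lemma~\ref{lemma:model} they have a single solution in $U\times\SO(3)$, and it is
transverse. A mod~$2$ intersection number is unchanged by a $C^0$--small
deformation. Hence, for generic large $T$, an odd number of points of $L$ lie in
$U\times\SO(3)\times\{T\}$.

For each $p\in N_{j-1}$, delete from $L$ the part where the neck is longer than this
$T$. What remains is a compact $1$--manifold. Its boundary consists of $N_j$
together with an odd number of points for each $p\in N_{j-1}$.
\end{proof}

This completes the proof of Theorem~\ref{thm:bplus}.

\section{Exotic $\R^4$'s in $\cp$}\label{sec:R4}

In this section manifolds are oriented, and embeddings are smooth and preserve
orientation unless otherwise stated.

\subsection{Casson handles}

By a \emph{core} we mean the interior of the manifold obtained by attaching a
Casson handle to $B^4$ along an unknot with framing $+1$. We need the following
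results of Casson \cite{Casson} and Freedman \cite{Freedman}; see also
\cite[Chapter~9]{GS} and \cite{G3}.
\begin{description}
\item[(C1)] Every core is homeomorphic to $\cp$ minus a point, and embeds in $\cp$.
\item[(C2)] Given two cores there is a third which embeds in both. (Any two Casson
handles have a common refinement.)
\item[(C3)] If $V$ is a simply-connected smooth $4$--manifold with classes
$a,b\in H_2(V;\z)$ such that $a\cdot a=a\cdot b=1$ and $b\cdot b=0$, then some core
embeds in $V$.
\end{description}

\begin{lemma}\label{lemma:Vm}
For every $m\ge3$ there is a compact simply-connected smooth $4$--manifold $V_m$
with $\partial V_m=-S_m$ and $b^+(V_m)=1$ in which some core embeds.
\end{lemma}

\begin{proof}
Let $F$ be a fibre of $\mathbb{CP}^1\times\mathbb{CP}^1$. Blow up a point of $F$ to
obtain an exceptional curve $E_1$, and then the point $F\cap E_1$ to obtain $E_2$.
For $i=2,\dots,m+1$ blow up a general point of $E_i$ to obtain $E_{i+1}$. The
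proper transforms of $F,E_1,\dots,E_{m+1}$ form a $D_{m+2}$ configuration of
$(-2)$--curves, so their regular neighbourhood is negative definite with boundary
$S_m$. The complement of the configuration is simply-connected, since it contains
$\C\times\mathbb{CP}^1$ as a Zariski open subset. Deleting the neighbourhood thus
leaves a simply-connected manifold with boundary $-S_m$ and $b^+=1$.

Choose a homology class $a_0$ of square $s>0$ in this manifold. Let $V_m$ be the
connected sum with $s$ copies of $\cpb$, with exceptional classes $e_1,\dots,e_s$.
Then (C3) applies to $a:=a_0+e_1+\dots+e_{s-1}$ and $b:=a+e_s$.
\end{proof}

\begin{lemma}\label{lemma:QC}
For every core $C$ there is a connected smooth $4$--manifold $Q_C$ such that
\begin{itemize}
\item $Q_C$ and $C$ are diffeomorphic outside compact subsets;
\item $Y_C:=\partial Q_C$ is an integral homology sphere;
\item $H_1(Q_C;\z)=0$, and no class in $H_2(Q_C;\z)$ has positive square.
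\end{itemize}
\end{lemma}

\begin{proof}
Let $T\subset C$ be a slightly shrunken copy of the union of $B^4$ and the first
stage of the Casson handle. It is homotopy equivalent to a wedge of $S^2$ and
finitely many circles, and the generator of $H_2(T)$ has square $1$. The second
stage provides immersed disks in $C\setminus\operatorname{int}T$ whose boundaries
form a basis for $H_1(T)$. Make these disks embedded by taking the connected sum
with $\cpb$ at each double point, and call the resulting ambient manifold $C^*$.

The union $T^*$ of $T$ and tubular neighbourhoods of the disks is a compact
$2$--handlebody with $H_1=0$ and intersection form $\langle1\rangle$. Its boundary
is therefore a homology sphere. Set $Q_C:=C^*\setminus\operatorname{int}T^*$. By
the Mayer--Vietoris sequence $H_1(Q_C)=0$, and $H_2(Q_C)$ is the orthogonal
complement of $H_2(T^*)$ in $H_2(C^*)$. This complement is negative definite
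because $b^+(C^*)=1$.
\end{proof}

We fix such a $Q_C$ for each core $C$ and set $\tau_C:=\min(1/4,\tau(Y_C))$.

\subsection{Disjoint embeddings}

For a compact manifold $X$ let $g(X)$ be the minimal number of generators of
$H_1(X;\z)$. In the next proposition it is essential that $\tau_C$ does not depend
on $m$.

\begin{prop}\label{prop:R}
Let $C$ be a core and $m\ge3$. There are an open subset $R\subset C$ homeomorphic
to $\R^4$ and a relatively compact open subset $B\subset R$ with the following
property. Let $X$ be a smooth compact connected oriented $4$--manifold with
\[\partial X=(-S_{l_1})\cup\dots\cup(-S_{l_q}),\qquad q\ge0,\]
and suppose that $X$ contains $n$ disjoint copies of $B$. If
\[\frac n{4m}+\sum_{i=1}^q\frac1{4l_i}<\tau_C\]
then $n+q\le b^+(X)+g(X)$.
\end{prop}

\begin{proof}
\textbf{Part (I): Two manifolds with the same end.} By Lemma~\ref{lemma:Vm} and
(C2) there is a core $C'$ which embeds in both $C$ and $V_m$. Let $P\subset C'$ be
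the topological $2$--sphere corresponding to a projective line under the
homeomorphism in (C1). Set
\[E:=C\setminus P,\qquad E':=Q_C\,\#\,(V_m\setminus P).\]
The sphere $P$ has a neighbourhood bounded by a locally flat $3$--sphere, which
splits off a topological $\cp$ summand. Hence $V_m\setminus P$ is simply-connected
and has no class of positive square. It follows that $H_1(E')=0$ and that $E'$ has
no class of positive square.

Each of $E,E'$ has two ends. One is the end of $C$, and the other is the end of
$C'\setminus P$ at $P$. Both are homeomorphic to $S^3\times\R$. We can therefore
choose disjoint closed neighbourhoods $U_1,U_2$ of these ends, common to $E$ and
$E'$, whose boundaries are smooth, compact and connected. In each $U_i$ choose a
smooth proper ray starting on $\partial U_i$. Joining the rays by an arc outside
$U_1\cup U_2$ gives proper lines $\ell\subset E$ and $\ell'\subset E'$. Set
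\[R:=E\setminus\ell,\qquad Q:=E'\setminus\ell'.\]
In both $E$ and $E'$, the union of $U_1\cup U_2$ with a tubular neighbourhood of
the arc is obtained by joining $U_1$ to $U_2$ by an oriented $1$--handle. Hence $R$
and $Q$ are diffeomorphic outside compact subsets. Moreover,
$\partial Q=Y_C\cup(-S_m)$ and $H_1(Q)=0$, and $Q$ has no class of positive square.

\textbf{Part (II): $R$ is homeomorphic to $\R^4$.} Adding a point to each end of
$E$ gives a closed topological manifold $\hat E$ with $\hat E\#\cp$ homeomorphic to
$\cp$. Thus $\hat E$ is a homotopy sphere, and $R$ is the complement of an arc in
it. By Alexander duality $R$ is acyclic. The arc consists of two points and a smooth
line, so its removal does not affect the connectedness or fundamental group of any
open subset of $\hat E$. In particular, $R$ is contractible. Since an arc is
contractible, each of its neighbourhoods contains a smaller connected one for which
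the inclusion is null-homotopic. Hence $R$ is simply-connected at infinity. By
\cite[Corollary~1.2]{Freedman}, $R$ is homeomorphic to $\R^4$.

\textbf{Part (III): The inequality.} Under such a homeomorphism, let $B\subset R$
correspond to an open round ball containing the compact set outside which $R$ is
identified with $Q$. Then an outer collar of $B$ is smoothly identified with an open
subset of $Q$. Using these collars, replace each of the $n$ copies of $B$ in $X$ by
the corresponding relatively compact part of $Q$. The result is a smooth compact
manifold $X'$ homeomorphic to $X\#n\hat Q$, where $\hat Q$ is the one-point
compactification of $Q$. By Part~(I),
\[H_1(X')\cong H_1(X),\qquad b^+(X')=b^+(X).\]
The boundary of $X'$ consists of $\partial X$ and $n$ copies each of $-S_m$ and
$Y_C$. Now kill $H_1(X')$ by surgery on $g(X)$ circles. Each surgery raises $b^+$ by
at most one. Applying Theorem~\ref{thm:bplus} to the resulting manifold gives
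$n+q\le b^+(X)+g(X)$.
\end{proof}

\section{Construction of the smooth structures}\label{sec:construction}

\subsection{End sums}

We recall Gompf's end sum \cite{G1}; see \cite{CG} for a detailed account. Let $M$ be
a smooth open $4$--manifold and $R^{(1)},R^{(2)},\dots$ a finite or infinite sequence
of smooth manifolds homeomorphic to $\R^4$. Choose a locally finite family of disjoint
smooth proper rays in $M$, one for each $R^{(i)}$, and such a ray in each $R^{(i)}$.
Form the connected sum of $M$ with the $R^{(i)}$ at the initial points of the rays, so
that the rays join up in pairs to form lines, and then delete these lines. The
resulting \emph{end sum} has the following properties.
\begin{description}
\item[(E1)] It is homeomorphic to $M$.
\item[(E2)] It contains disjoint copies of all the $R^{(i)}$.
\item[(E3)] Each of its relatively compact open subsets embeds in
$M_0\#R^{(1)}\#\cdots\#R^{(r)}$ for some $r$ and some relatively compact open
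$M_0\subset M$.
\end{description}
Here (E2) holds because deleting a smooth proper ray from a manifold does not change
its diffeomorphism type.

\subsection{Choice of summands}\label{subsec:choice}

Fix a closed connected \emph{non-orientable} smooth $4$--manifold $Z$, and let
$\tilde Z$ be its oriented double cover. Set $c:=b^+(\tilde Z)+g(\tilde Z)$ and define
integers $n_1,n_2,\dots$ by
\begin{equation}\label{eqn:nj}
n_j:=c+3+\sum_{i<j}(n_i+2).
\end{equation}
We choose cores $C_j$ and integers $m_{j+1}\ge3$ inductively, starting with any core
$C_1$. Given $C_1,\dots,C_j$, take $m_{j+1}$ so large that
\[\frac{n_j+n_{j+1}+2}{4m_{j+1}}<2^{-j}\min(\tau_{C_1},\dots,\tau_{C_j}),\]
and let $C_{j+1}$ be a core which embeds in $V_{m_{j+1}}$. Summing these inequalities
we find that, for every $j\ge1$,
\begin{equation}\label{eqn:tail}
\frac{n_j}{4m_{j+1}}+\sum_{i>j}\frac{n_i+2}{4m_i}<\tau_{C_j}.
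\end{equation}
Let $B_j\subset R_j\subset C_j$ be given by Proposition~\ref{prop:R} with $C=C_j$ and
$m=m_{j+1}$.

Since $Z$ is non-orientable, the orientation of a summand is irrelevant in a connected
sum with $Z$. We call a smooth open $4$--manifold $M$ \emph{admissible} if each of its
relatively compact open subsets embeds smoothly in
\[Z\#2C_1\#\cdots\#2C_r\]
for some $r$. For such an $M$ and any set $I$ of positive integers, let $M_I$ be an end
sum of $M$ with $n_j$ copies of $R_j$ for every $j\in I$. The rays may be chosen
arbitrarily.

\begin{prop}\label{prop:distinct}
Let $M$ be admissible. If there is a smooth embedding $M_I\to M_J$, with no condition
on orientations, then $I\subset J$.
\end{prop}

\begin{proof}
Suppose $j\in I\setminus J$. By (E2), some relatively compact open subset of $M_J$
contains $n_j$ disjoint copies of $B_j$. By (E3), admissibility, and the inclusions
$R_i\subset C_i$, that subset embeds in
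\[Z\#a_1C_1\#\cdots\#a_rC_r\]
for some $r\ge j$, where $a_i\le n_i+2$ for all $i$ and $a_j\le2$. The oriented double
cover of this manifold is the connected sum of $\tilde Z$ with $a_i$ copies each of
$C_i$ and $-C_i$ for every $i$. Each copy of $B_j$ has two lifts to the cover, one of
which preserves orientation.

Now embed each summand $-C_i$ in $\cpb$. Embed each summand $C_i$ in $\cp$ if $i\le j$,
and in $V_{m_i}$ if $i>j$. We obtain a compact connected oriented manifold $X$
containing $n_j$ disjoint, correctly oriented copies of $B_j$. Its boundary has
$q:=\sum_{i>j}a_i$ components, namely $a_i$ copies of $-S_{m_i}$ for each $i>j$.
Furthermore, $H_1(X)\cong H_1(\tilde Z)$, so by \eqref{eqn:nj},
\[b^+(X)+g(X)=c+\sum_{i\le j}a_i+q\le c+2+\sum_{i<j}(n_i+2)+q<n_j+q.\]
In view of \eqref{eqn:tail}, this contradicts Proposition~\ref{prop:R}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

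\subsection{Proof of Theorem~\ref{thm:main}}

The manifold $Z_\infty$ is homeomorphic to the complement in itself of a closed ball
together with a ray leading from that ball to infinity. Hence $Z_\infty$ embeds in
$(Z\#Z')_\infty$ for any closed connected $Z'$. The Kirby--Siebenmann invariant of
$Z\#Z\#\rp^4$ vanishes, so this manifold becomes smoothable after connected sum with
finitely many copies of $S^2\times S^2$ \cite[Section~8.6]{FQ}. We may therefore assume
that $Z$ is smooth and non-orientable.

Make the choices of Subsection~\ref{subsec:choice} for this $Z$. Let $\mathcal Z$ be the
smooth manifold defined in the same way as $Z_\infty$, but with $C_j\#(-C_j)$ in place
of the $j$th copy of $\cp\#\cpb$. Then $\mathcal Z$ is admissible. By (C1) it is
homeomorphic to the complement in $Z_\infty$ of a sequence of points tending to the
unique end of $Z_\infty$. Choose a proper ray through all these points which is smooth
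in the standard structure on $Z_\infty$. Its complement is homeomorphic to $Z_\infty$.
Thus $Z_\infty$, and with it $M$, embeds topologically as an open subset of
$\mathcal Z$.

The induced smooth structure on $M$ is admissible. The theorem now follows from (E1) and
Proposition~\ref{prop:distinct}.\qed

\subsection{Proof of Theorem~\ref{thm:cases}}

\textbf{(i)} After doubling the compact manifold, if necessary, we can assume that $M$ is
an open subset of a closed connected manifold $Z$. As $M$ is not compact it misses a
point. The complement of a point in $Z$ is homeomorphic to the complement of a closed
ball, and so embeds in $Z_\infty$. Now apply Theorem~\ref{thm:main}.

\textbf{(ii)} Let $Y\times[0,\infty)\subset M$ be the collar and set
$U:=Y\times(1,\infty)$. If $M\setminus U$ is compact then $M$ is homeomorphic to its
interior, and (i) applies. Otherwise $M\setminus U$ is a connected non-compact manifold,
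so it is smoothable by Quinn's theorem \cite[Section~8.2]{FQ}. This gives a smooth
structure on $M$ in which $Y\times[1,\infty)$ is a smooth product.

The manifold $U$ is admissible for $Z:=(Y\times S^1)\#\rp^4$. Form the end sums $U_I$
using a locally finite family of rays in $Y\times[2,\infty)$, and let $M_I$ be the end
sum of $M$ with the same summands along the same rays. Then $M_I$ is homeomorphic to $M$,
and $U_I$ is a component of the complement of a smoothly embedded copy of $Y$ in $M_I$.

In a given smooth manifold there are only countably many isotopy classes of smooth
embeddings of $Y$, because the space of embeddings is separable and locally path
connected. Hence only countably many diffeomorphism types occur as components of their
complements. The $U_I$ are pairwise non-diffeomorphic by
Proposition~\ref{prop:distinct}. Each diffeomorphism type therefore contains only
countably many of the $M_I$, so there are continuum many types.

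\textbf{(iii)} Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:handles}
below.\qed

\subsection{Proof of Theorem~\ref{thm:R4}}

Take $Z:=\rp^4$ in Subsection~\ref{subsec:choice}, and let $R$ be an end sum of $\R^4$
with $n_j$ copies of $R_j$ for every $j$. Suppose $R$ embeds in a compact manifold, which
we may take to be closed and connected. If that manifold is non-orientable we lift the
embedding to its oriented double cover. Thus $R$ embeds in a closed connected oriented
manifold $X$. For each $j$, at least $n_j/2$ of the copies of $B_j$ are correctly oriented
in one of $\pm X$. By \eqref{eqn:tail} and Proposition~\ref{prop:R},
\[n_j/2\le b_2(X)+g(X)\]
for all $j$. This is impossible since $n_j\to\infty$.\qed

\appendix

\section{Embedding handlebodies}

The following is an application of standard surgery arguments.

\begin{prop}\label{prop:handles}
Let $M$ be a smooth open $4$--manifold with a proper Morse function $M\to[0,\infty)$
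having only finitely many critical points of index greater than $2$. Then $M$ embeds in
$Z_\infty$ for some closed connected $Z$.
\end{prop}

\begin{proof}
We can write $M$ as a union of non-empty compact submanifolds
$K_0\subset K_1\subset\cdots$, where $K_{i+1}$ is obtained from $K_i$ by adding a collar
and at most one handle of index at most $2$. Let us call an embedding of $K_i$ in a closed
manifold \emph{good} if the closure $N$ of its complement is connected and the orientation
character $\pi_1(N)\to\z/2$ is an isomorphism.

To obtain a good embedding $K_0\subset Z$, start with the double of $K_0$. Join the
components of the complement of $K_0$ by connected sums and add a summand $\rp^4$ to it.
Then perform surgery on finitely many circles which generate the kernel of its orientation
character.

Suppose we have a good embedding of $K_i$ in the connected sum of $Z$ with finitely many
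copies of $\cp\#\cpb$. A collar or a $0$--handle can clearly be embedded in $N$. A
$1$--handle can be embedded along an arc in $N$, since both orientation behaviours are
realized by arcs with the given end-points. In these cases the extended embedding is again
good.

Now consider a $2$--handle with attaching map $\varphi:S^1\times D^2\to\partial N$. Using a
collar $\partial N\times[0,3]$, perform surgery on $S^1\times(D^2\times[1,2])$, replacing it
by $D^2\times\partial(D^2\times[1,2])$. In the new manifold,
\[(S^1\times D^2\times[0,1])\cup(D^2\times D^2\times\{1\})\]
is a $2$--handle attached by $\varphi$. The meridian of its core bounds a disk in the
complement of the handle, so deleting the handle does not change the fundamental group. The
attaching circle preserves orientation and is therefore null-homotopic in $N$. Hence the
surgery amounts to a connected sum with an $S^2$--bundle over $S^2$
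\cite[Section~5.2]{GS}. After adding one more copy of $\cp\#\cpb$ we have, in either case,
added two copies of $\cp\#\cpb$ to the interior of $N$. This gives a good embedding of
$K_{i+1}$ extending that of $K_i$.

We can arrange that all the embeddings miss a fixed point $z\in Z$, and that the connected
sums are taken along balls converging to $z$. The union of the embeddings is then an
embedding $M\to Z_\infty$.
\end{proof}

\end{document}
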